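# Mass generation and Debye screening in the sine-Gordon model for all β² < 8π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional sine-Gordon model without a bare mass has a mass gap throughout the subcritical range $0<\beta^2<8\pi$. On $\mathbb Z^2$ this holds at every activity $z>0$, and the mass is of order $z^{1/(2-\beta^2/4\pi)}$ as $z\downarrow0$. Consequently the lattice Coulomb gas has exponential Debye screening up to the Kosterlitz–Thouless value $8\pi$. The continuum limit exists on the whole plane, is non-Gaussian, and satisfies the Osterwalder–Schrader axioms with a mass gap. The proof does not use integrability.

## 1. Introduction

Hairer and Shen [HS] constructed the sine-Gordon dynamics on a torus, locally in time, for $\beta^2<16\pi/3$. One of their motivations is the equilibrium picture: the model describes a gas of charges that forms a plasma at high temperature and undergoes a Kosterlitz–Thouless transition at $\beta^2=8\pi$. The short-distance part of this picture is now well understood. The long-distance part says that, for every $\beta^2<8\pi$, an arbitrarily weak cosine localises the field and generates a mass. We prove this statement.

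### Results

Fix $0<\beta^2<8\pi$ and $z_*<\infty$. For $0<z\le z_*$ put
$$\kappa=2-\frac{\beta^2}{4\pi},\qquad a=\frac{2\pi}\beta,\qquad \xi=\max(1,z^{-1/\kappa}).$$
Constants $c,C$ depend only on $\beta$ and $z_*$. Write $\phi(f)=\sum_xf_x\phi_x$ and $\mathcal E(\phi)=\sum_e(\nabla_e\phi)^2$, the sum running over nearest-neighbour edges. For finite $\Lambda\subset\mathbb Z^2$, let $\mu^0_\Lambda$ be the probability measure on fields vanishing outside $\Lambda$ with density proportional to
$$\exp\Big(-\tfrac12\mathcal E(\phi)+z\sum_{x\in\Lambda}\cos\beta\phi_x\Big).\tag{1.1}$$

The *mass* of a random field is the supremum of those $m$ for which
$$|\operatorname{Cov}(H_1,H_2)|\le e^{-md}\sqrt{\operatorname{Var}H_1\operatorname{Var}H_2}\tag{1.2}$$
whenever $H_1,H_2\in L^2$ depend on the field in two axis-parallel half-planes at distance $d$. For a reflection positive field this is the spectral gap of the Hamiltonian.

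**Theorem 1 (lattice).** *As $\Lambda\uparrow\mathbb Z^2$, $\mu^0_\Lambda$ converges to a translation-invariant Gibbs measure $\mu_z$ with the following properties.*

*(a) $\mu_z(e^{\phi(f)})\le2$ whenever $\xi\|f\|_2\le c$. For every real $\alpha$, $\mu_z(\cos\alpha\phi_0)\ge c_\alpha\xi^{-\alpha^2/4\pi}$.*

*(b) The mass $\mathfrak m(z)$ of $\mu_z$ is at least $c/\xi$. For small $z$,*
$$c\,z^{1/\kappa}\le\mathfrak m(z)\le C\,z^{1/\kappa}.$$

In particular the symmetry $\phi\mapsto\phi+a$ is spontaneously broken.

**Theorem 2 (continuum).** *Fix $\lambda>0$. Let $\phi$ have law $\mu_z$ with $z=\lambda\varepsilon^\kappa$, and put $\phi^\varepsilon(x)=\phi_{\lfloor x/\varepsilon\rfloor}$. As $\varepsilon\downarrow0$, $\phi^\varepsilon$ converges in law in $\mathcal S'(\mathbb R^2)$. The limit is non-Gaussian and satisfies the Osterwalder–Schrader axioms, including full Euclidean invariance. Its vacuum is unique, and its mass is $M_\beta\lambda^{1/\kappa}$ with $0<M_\beta<\infty$.*

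The interaction in Theorem 2 is $\lambda\int\varepsilon^{-\beta^2/4\pi}\cos\beta\phi^\varepsilon$, which is the Wick renormalisation used in [HS].

The measure (1.1) is dual to the two-component lattice Coulomb gas with inverse temperature $\beta^2$ and activity $z/2$. In that gas the charges satisfy $\langle q_xq_y\rangle=-z^2\mu_z(\sin\beta\phi_x\sin\beta\phi_y)$ for $x\ne y$. The free energy of two external charges $\pm\alpha$ is $-\log\mu_z(\cos\alpha\beta(\phi_x-\phi_y))$. Theorem 1 therefore gives the following.

**Corollary 3 (Debye screening).** *For all $\beta^2<8\pi$ and $z>0$, charge correlations decay exponentially. The free energy of two external charges $\pm\alpha$, fractional or not, converges exponentially fast to a finite limit as they separate.*

The threshold is sharp: for $\beta^2>8\pi$ and small activity, screening fails [FS, MK].

### Previous results

*Short distances.* The dynamics is locally well posed for $\beta^2<8\pi$ [CHS]; see [BC] for global results below $6\pi$. Ultraviolet stability and finite-volume constructions are in [F, NRS, DH, Pe, Me, BRV], and now cover all $\beta^2<8\pi$. With a bare mass and small coupling there are volume-uniform results for $\beta^2<6\pi$ [GM] and for $\beta^2<8\pi$ [Ra].

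*No bare mass, infinite volume.* The field modulo constants was constructed in [FP, BW]. Screening was known in the high-temperature Debye–Hückel regime [Br, BF, Y]. A mass gap was also known at $\beta^2=4\pi$, through free fermions [BW, BMW]. For general $\beta$, Bauerschmidt, Mason and Webb [BMW, §1] list symmetry breaking, positivity of the one-point functions and positivity of the mass as open. Intermediate phases between $4\pi$ and $8\pi$ were conjectured in [GN] and argued against in [FLL]. Corollary 3 shows that, for the lattice gas, exponential screening persists throughout that interval.

*Related recent work.* D'Alimonte and Lammers [DL] prove screening for a lattice Coulomb gas in its disordered regime. The preprint [O1] treats the rough phase of the integer-valued Gaussian field. The preprint [Bh] constructs a massive theory at the endpoint $\beta^2=8\pi$, along a trajectory with running stiffness. We use none of these results.

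We do not compute $M_\beta$, determine the particle spectrum, or compare with other ultraviolet regularisations.

### Outline

Perturbation theory shows that a free square of side $\xi$ has a small but definite preference for the minima of the potential (§3). By monotonicity in $z$, so does every larger square. Moving $n$ charges across a large square then costs only $O(n)$. On the other hand, any surviving macroscopic gradient fluctuation must be Gaussian, which would make the cost quadratic in $n$. Hence no such fluctuation survives (§4), and a contour expansion gives localisation (§5).

The mass is not known to be monotone under these comparisons, so the gap needs a separate argument. We show that long sign clusters are unlikely (§6). This verifies a finite-size criterion for a spectral gap (§7).

Besides standard probability, we use four published results: the finite-range decomposition [Ba], the cluster expansion [KP], Jones's travelling salesman theorem [J], and the reconstruction theorem [OS].

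## 2. Correlation inequalities

A *Ginibre measure* is a probability measure on a finite-dimensional space with density proportional to $\exp(-\frac12Q(\phi)+\sum_jz_j\cos u_j(\phi))$. Here $Q$ is a positive definite quadratic form, the $u_j$ are linear, and $z_j\ge0$.

We allow two limiting cases. The first is a linear constraint, obtained by letting part of $Q$ tend to infinity. In the second, $Q$ vanishes on the indicators of some disjoint vertex sets, and the field on each set is taken modulo global shifts in $a\mathbb Z$. Expectations of observables invariant under these shifts are the limits of those for $Q+\epsilon|\phi|^2$. The inequalities below pass to both limits.

**Lemma 2.1.** *Let $u,v$ be linear forms.*

*(G1) Increasing $Q$ or the $z_j$ increases $\langle\cos u\rangle$ and the density at zero of any set of coordinates. It decreases $\langle e^u\rangle$ and $\langle u^2\rangle$. Also $\operatorname{Cov}(|u|,\cos v)\le0$.*

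*(G2) $\langle\cos(u+v)\rangle\ge\langle\cos u\rangle^2\langle\cos v\rangle^2$, $\ \langle\cos u\rangle\ge e^{-\langle u^2\rangle/2}$, and $\langle e^u\rangle\ge e^{\langle u^2\rangle/2}$.*

*(G3) Let $Q(\phi,t)\ge0$ be a quadratic form in $\phi$ and a parameter $t$, with partition function $Z(t)$. Then $Z(t)/Z(0)$ decreases as $Q$ increases.*

These go back to [Gi, FP, MMP]; (G2) is of the type found in [RS]. We include the proof.

*Proof.* Take independent copies $\phi,\phi'$ and put $\phi^\pm=(\phi\pm\phi')/2$. The joint density is proportional to
$$\exp\Big(-Q(\phi^+)-Q(\phi^-)+2\sum_jz_j\cos u_j(\phi^+)\cos u_j(\phi^-)\Big).$$
Expanding the last term shows that $\mathcal B(H,H')=E[H(\phi^+)\overline{H'(\phi^-)}]$ is positive semidefinite. Now
$$\operatorname{Cov}(\cos u,\cos v)=2\mathcal B(\sin u\sin v,\sin u\sin v)\ge0,$$
$$\operatorname{Cov}(\cosh u,\cos v)=-2\mathcal B(\sinh u\sin v,\sinh u\sin v)\le0.$$
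Second-order expansion gives the corresponding inequalities for squares. Then (G1) follows by differentiation, Fourier inversion, and the identity $|u|=\frac2\pi\int_0^\infty(1-\cos tu)t^{-2}dt$.

Cauchy–Schwarz for $\mathcal B$, applied to $e^{i(u\pm v)}$, gives
$$\langle\cos u\rangle^2\langle\cos v\rangle^2\le\langle\cos(u+v)\rangle\langle\cos(u-v)\rangle,$$
and both factors on the right lie in $[0,1]$. Applied to $e^{2u}$ and $1$, it gives $\langle e^u\rangle^4\le\langle e^{2u}\rangle$. Iterating these with $2^{-k}u$ proves (G2).

For (G3), duplicate $(\phi,t)$ with $(\phi',0)$. Both rotated variables have parameter $t/2$, so positivity persists. Hence $\langle u^2\rangle_t-\langle u^2\rangle_0=4E[u^+u^-]\ge0$ for every linear form $u(\phi,t)$. ∎

For a rectangle $\Lambda$ with free or periodic boundary conditions, $\langle\cdot\rangle_\Lambda$ denotes the measure (1.1) on $\mathbb R^\Lambda/a\mathbb Z$. We write $\mathcal E_\Lambda$ for its Dirichlet form and $\bar\phi$ for the spatial mean. All rectangles have aspect ratio at most 2, and distances are in $\ell^\infty$.

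We use (G1) mainly in two ways. *Gaussian domination* is comparison with $z=0$, where $\sum_ej_e\nabla_e\phi$ has variance at most $\sum_ej_e^2$. *Decoupling* is comparison with independent free squares, obtained by deleting edges.

We also need an elementary bound. Let $f$ be a function on a square $B$ of side $R$, let $f(B)=\sum_Bf$, and let $f_j$ be the sum of $|f|$ over row $j$. For every function $k$,
$$|k(f)-f(B)\bar k_B|^2\le C R\sum_jf_j^2\;\mathcal E_B(k).\tag{2.1}$$
Indeed, $k_x$ differs from its row average by at most $(R\,\mathcal E_{\rm row}(k))^{1/2}$, and each row average differs from $\bar k_B$ by at most $\mathcal E_B(k)^{1/2}$. The same bound holds with columns in place of rows.

## 3. Short distances

We use the Polchinski flow and its stochastic-control form, in the spirit of [GM, Me]. Gaussian domination takes care of large fields.

### 3.1. Decomposition

Let $\Lambda$ be $\mathbb Z^2$ or a free or periodic rectangle, with graph Laplacian $\mathcal L\geq0$. Let $s\ge1$ be at most its shorter side. Following [Ba], fix an even Schwartz function $\chi\ge0$ with Fourier support in $[-1,1]$ and $\int_0^\infty t\chi(t)dt=1$. Put
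$$P_r(2-2\cos x)=\sum_{n\in\mathbb Z}\chi(r(x-2\pi n)),\qquad\Gamma_r=\tfrac12r^2P_r(\mathcal L/2).$$
Then $P_r$ is a polynomial of degree at most $r$, and $\int_0^\infty\Gamma_r\,dr/r=\mathcal L^{-1}$ on nonconstant modes. The range $r\le1$ contributes a multiple of the identity. We spread this contribution over $[\frac12,1]$, so that all scales satisfy $r\ge\frac12$.

The kernel $\Gamma_r$ is positive semidefinite and has range at most $r$. Summing over Fourier modes gives
$$|\nabla_x^i\nabla_y^j\Gamma_r(x,y)|\le Cr^{-i-j}\qquad(i,j\in\{0,1\},\ r\le s).\tag{3.1}$$
For $i=j=1$ this holds for all $r$.

On $\mathbb Z^2$, expanding the symbol of $\mathcal L$ gives $\Gamma_r(x,y)=\bar\Gamma((x-y)/r)+O(r^{-2})$. Here $\bar\Gamma$ is smooth, radial and compactly supported, with $\bar\Gamma(0)=1/2\pi$. Put $G_{t,r}=\int_t^r\Gamma_u\,du/u$. The method of images gives, in every geometry,
$$G_{t,r}(x,x)\ge\tfrac1{2\pi}\log(r/t)-C\qquad(t\le r\le s).\tag{3.2}$$
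Equality holds up to $O(1)$ at distance at least $r/4$ from any free boundary.

Let $\mathsf P_{t,r}$ be convolution with the Gaussian of covariance $G_{t,r}$. Let $\psi_r$ be the field with gradient covariance given by $G_{r,\infty}$ and with an independent constant mode uniform modulo $a$. Denote its law by $\mathbb P_r$. Thus $\psi_{1/2}$ is the free field modulo $a$.

Put the activity on a finite set $D\subset\Lambda$. For $\frac12\le t\le r\le s$ define
$$V_r(\psi)=\sum_{x\in D}e^{-\beta^2G_{1/2,r}(x,x)/2}\cos\beta\psi_x,\qquad Y^t_r=\log\mathsf P_{t,r}e^{zV_t},\qquad\nu^t\propto e^{Y_s^t}\,\mathbb P_s.$$
Then $\nu=\nu^{1/2}$ is the law of $\psi_s$ in the interacting model, and $\nu^t$ is its law in the model with ultraviolet cutoff $t$.

### 3.2. Perturbation theory

Say that $H\in\mathcal F_r(b)$ if
$$H(\psi)=\text{const}+\sum_{x\in D}\int e^{i(q,\psi)}\,m_x(dq),\qquad |m_x|\le b/r^2,$$
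where $|m_x|$ is total variation. The complex measure $m_x$ must be carried by forms
$$(q,\psi)=k\beta\psi_x+\sum_ej_e\nabla_e\psi.$$
Here $k\in\mathbb Z$ with $|k|\le A$, and $j$ is *complex*, supported within distance $Ar$ of $x$, with $\|j\|_1\le Ar$. We suppress $A$ from the notation. It stays bounded because we work to a fixed order.

**Lemma 3.1.** *(i) If $H\in\mathcal F_r(b)$ and $H'\in\mathcal F_r(b')$, then $[H,H']_r:=(\partial H,\Gamma_r\partial H')\in\mathcal F_r(Cbb')$, with zero constant. Here $\partial$ is the gradient in the field.*

*(ii) If $H\in\mathcal F_t(b)$ is even and $t\le r$, then $\mathsf P_{t,r}H\in\mathcal F_r(Cb(r/t)^\kappa)$.*

*Proof.* (i) By (3.1), $(q,\Gamma_rq')$ is bounded. It vanishes unless the base points $x,x'$ are within distance $Cr$. Write $\psi_{x'}$ as $\psi_x$ plus gradients along a path, and sum over the $O(r^2)$ choices of $x'$.

(ii) Convolution multiplies each term by $e^{-(q,G_{t,r}q)/2}$. By (3.1), $(q,G_{t,r}q)=k^2\beta^2G_{t,r}(x,x)+O(1)$. If $k\ne0$, (3.2) gives a factor $C(r/t)^{\kappa-2}$, as required.

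If $k=0$, the factor is bounded. Evenness lets us replace $e^{i(q,\psi)}$ by $\cos(q,\psi)$. Now use
$$\cos u-1=\frac1{2\pi i}\oint_{|w|=2r/t}\frac{\cos wu}{w^2(w-1)}\,dw.$$
The forms $\pm wq$ are admissible at scale $r$, and the contour measure has total variation at most $(t/r)^2$. So these terms belong to $\mathcal F_r(Cb)$. ∎

The function $Y^t_r$ solves $r\partial_rY=\frac12\operatorname{tr}(\Gamma_r\partial^2Y)+\frac12[Y,Y]_r$. Its Taylor coefficients in $z$ are the even functions $Y_r^{t,1}=V_r\in\mathcal F_r(Cr^\kappa)$ and
$$Y_r^{t,k}=\frac12\sum_{i+j=k}\int_t^r\mathsf P_{u,r}[Y_u^{t,i},Y_u^{t,j}]_u\,\frac{du}u\qquad(k\ge2).$$
Induction and Lemma 3.1 give
$$Y_r^{t,k}\in\mathcal F_r(C_kr^{k\kappa}),\qquad Y_r^{1/2,k}-Y_r^{t,k}\in\mathcal F_r\big(C_kr^{k\kappa}(t/r)^{\kappa/2}\big).\tag{3.3}$$
For the first bound we integrate $(r/u)^\kappa u^{k\kappa}$ against $du/u$. For the second, the integrand has the extra factor $\min(1,(t/u)^{\kappa/2})$. Both integrals are dominated by $u\asymp r$, because $(k-1)\kappa>\kappa/2$.

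### 3.3. A nonperturbative comparison

Fix an integer $N\ge4$ with $N\kappa>2$. Write $\operatorname{Ent}$ for relative entropy and $\|\cdot\|$ for total variation.

**Proposition 3.2.** *Let $\zeta=zs^\kappa\le1$ and $n=|D|/s^2$. Then $\operatorname{Ent}(\nu|\mathbb P_s)\le Cn\zeta$, and*
$$\|\nu-\nu^t\|^2\le Cn\big(\zeta^N+\zeta^2(t/s)^{\kappa/2}\|\nu-\nu^t\|^{1/2}\big).\tag{3.4}$$

*Proof.* Call a random field *$r$-regular* if, for each $A$, we have $E\exp(\sum_ej_e\nabla_e\psi)\le C_A$ for all real $j$ with $\|j\|_1\le Ar$. On such a field, an element of $\mathcal F_r(b)$ minus its constant has $L^2$ norm at most $C|D|b/r^2$. By Gaussian domination and (3.1), $\psi_r$ is $r$-regular under each of our interacting measures.

Fix $t$ and write $Y=Y^t$, $\zeta_r=zr^\kappa$, and $U_r=\sum_{k<N}z^kY_r^{t,k}$. Then $U$ solves the equation for $Y$ with an additional term $-\mathcal R_r$. By (3.3), $\mathcal R_r\in\mathcal F_r(C\zeta_r^N)$ with zero constant. Moreover $U_t=Y_t$.

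Run the field from scale $s$ down to scale $t$, in the time $\log(s/r)$, with diffusion matrix $\Gamma_r$ and a bounded drift $\Gamma_rb_r$. Write $|v|_r^2=(v,\Gamma_rv)$. Itô's formula for $Y-U$ gives
$$E(Y_s-U_s)(\psi_s)=E\int_t^s\Big(\mathcal R_r+\tfrac12|b_r-\partial Y_r|_r^2-\tfrac12|b_r-\partial U_r|_r^2\Big)\frac{dr}r.\tag{3.5}$$

First take $\psi_s\sim\nu^t$ and $b=\partial Y$. This is the Doob transform describing the interacting measure, so $\psi_r$ is $r$-regular. Since $N\kappa>2$,
$$\nu^t(Y_s-U_s)\le C|D|\int_t^sr^{-2}\zeta_r^N\,\frac{dr}r\le Cn\zeta^N.\tag{3.6}$$

Next let $\psi_s$ have any $s$-regular law $\rho$. We have $\partial U_r=\operatorname{Re}\sum_x\int iq\,e^{i(q,\psi)}m_x(dq)$ with $|m_x|\le C\zeta_r/r^2$. Define $b_r$ by replacing each exponential by its radial projection onto the disc of radius $1/\zeta_r$. This drift is bounded and Lipschitz, and $|\nabla\Gamma_rb_r|\le C/r$. Hence $\psi_r$ is again $r$-regular.

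The projection changes an exponential by at most $\zeta_r^N|e^{i(q,\psi)}|^{N+1}$. As in Lemma 3.1(i), it follows that $E|b_r-\partial U_r|_r^2\le C|D|r^{-2}\zeta_r^N$. So (3.5) gives
$$\rho(Y_s-U_s)\ge-Cn\zeta^N.\tag{3.7}$$

Now $\operatorname{Ent}(\nu|\mathbb P_s)+\operatorname{Ent}(\mathbb P_s|\nu)=(\nu-\mathbb P_s)(Y^{1/2}_s)$. This is at most $Cn\zeta$, by (3.3), (3.6) and (3.7). Likewise
$$\operatorname{Ent}(\nu|\nu^t)+\operatorname{Ent}(\nu^t|\nu)=(\nu-\nu^t)(Y_s^{1/2}-Y_s^t)\le Cn\zeta^N+(\nu-\nu^t)(U_s^{1/2}-U^t_s).$$
The first-order terms cancel in the last difference. Then (3.3), Cauchy–Schwarz and Pinsker's inequality give (3.4). ∎

### 3.4. Two consequences

**Lemma 3.3.** *Let $\Lambda$ be a free square of side $s$. Let $y$ be the average of $\phi$ over $\Lambda$ or over one of its sides. Then $\langle\cos\beta y\rangle_\Lambda\ge c\min(1,zs^\kappa)^2$.*

*Proof.* By monotonicity in $z$ we may assume that $\zeta=zs^\kappa$ is small. Take $D=\Lambda$ and $t=s$ in (3.4). This gives $\|\nu-\nu^s\|\le C\zeta^{4/3}$. Since $|zV_s|\le C\zeta$,
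$$\nu^s(\cos\beta\bar\psi)=\frac z2\sum_xe^{-\frac{\beta^2}2[G_{1/2,s}(x,x)+\operatorname{Var}_{\mathbb P_s}(\psi_x-\bar\psi)]}+O(\zeta^2)\ge c\zeta.$$
For the last step we use the equality case of (3.2) in the middle of the square. Thus $\nu(\cos\beta\bar\psi)\ge c\zeta$.

The joint interacting law of $(\phi,\psi_s)$ is a Ginibre measure. The form $y-\bar\psi_s$ has bounded variance at $z=0$, by (2.1) and the operator bound $\|G_{1/2,s}\|\le Cs^2$. Now apply (G2). ∎

The next lemma says that a nearby curve of zero boundary values has a visible effect.

**Lemma 3.4.** *There are a dyadic $r_0\in[c\xi,\xi]$ and a family $\mathcal G$ of at most four mean-zero functions, bounded by $Cr_0^{-2}$ and supported within distance $4r_0$ of $b_0=[0,r_0)^2$, with the following property.*

*Let the free or periodic rectangle $\Lambda$ contain the $10r_0$-neighbourhood of $b_0$. Let $K$ contain a path from $b_0$ to distance $6r_0$. Then every Ginibre measure $\mu'$ with $Q\ge\mathcal E_\Lambda$ and $\phi|_K=0$ satisfies*
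$$\max_{g\in\mathcal G}\big[\mu'(\cos\phi(g))-\langle\cos\phi(g)\rangle_\Lambda\big]\ge c.$$

*Proof.* First suppose $z$ is small. Let $h(x)=h_0(x/r_0)$, where $h_0$ is smooth, equals 1 on $[-2,2]^2$, and vanishes outside $[-3,3]^2$. Take $\mathcal G=\{g\}$ with $g=\mathcal Lh$. Note that $\mathcal E(h)\le C$.

For the free field vanishing on $K$, the variance of $\phi(g)$ is $\mathcal E(h)-\min\{\mathcal E(k):k=h\text{ on }K\}$. Near $b_0$, the set $K$ contains two paths of diameter at least $r_0$, one where $h=1$ and one where $h=0$. Apply (2.1) to the uniform measure on $r_0$ points of either path, chosen in distinct rows or in distinct columns. This shows that the minimum is at least $c$. Hence
$$\mu'(\cos\phi(g))\ge e^{-\mathcal E(h)/2}+c'.$$

To bound $\langle\cos\phi(g)\rangle_\Lambda$ from above, we may take $\Lambda$ periodic, by (G1). Let $s=\delta r_0$ and $D=\Lambda$. Let $\phi'$ be $\psi_s\sim\nu$ plus an independent Gaussian field of covariance $G_{1/2,s}$. By Gaussian domination, $\phi(g)$ and $\phi'(g)$ are both within $Cs\|g\|_2\le C\delta$ of $\psi_s(g)$ in $L^2$.

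The entropy of $\phi'$ relative to the free field is at most $C|\Lambda|s^{-2}\zeta$. There are $c|\Lambda|/r_0^2$ translates of $h$ with separated supports, and the corresponding variables $\phi(g)$ are independent under the free field. By superadditivity of entropy and translation invariance, each marginal has relative entropy at most $C\zeta/\delta^2$. Therefore
$$\langle\cos\phi(g)\rangle_\Lambda\le e^{-\mathcal E(h)/2}+C\delta+C\sqrt\zeta/\delta.$$
Choose $\delta$ small, and then $r_0/\xi$ small, so that the errors total at most $c'/2$. This is compatible with $s\ge1$ when $z$ is below some $z_1>0$.

For $z_1\le z\le z_*$, take $r_0=1$ and $\mathcal G=\{\delta_0-\delta_y:y\sim0\}$. One of these forms vanishes under $\mu'$. Under $\langle\cdot\rangle_\Lambda$, the conditional law of $\phi_0$ dominates $e^{-2z_*}$ times a Gaussian of variance $\frac14$. So $\langle\cos\phi(g)\rangle_\Lambda\le1-c$. ∎

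## 4. Large free squares are rigid

From now on $L$ is dyadic and $\ell=L/\xi$. All limits $\ell\to\infty$ are taken along arbitrary sequences of pairs $(z,L)$, so they are uniform in $z$. Write $\langle\cdot\rangle_L$ for the free square of side $L$.

**Proposition 4.1.** *As $\ell\to\infty$, $\langle(y-\bar\phi)^2\rangle_L\to0$ for each side average $y$, and $\langle\cos\beta\bar\phi\rangle_L\to1$.*

*Proof.* **Step 1: the extremal fluctuation is Gaussian.** Let $X$ be the right side average minus the left side average. Equivalently, $X=L^{-1}\sum_{e\text{ horizontal}}\nabla_e\phi$. Put $u_L=\langle X^2\rangle_L\le1$ and $u^*=\limsup_{\ell\to\infty}u_L$. Take a sequence along which $u_L\to u^*$.

For fixed dyadic $n$, cut the square into $n^2$ squares, with corresponding variables $X_i$. Then $X=n^{-1}\sum_iX_i+X''$, where $X''$ has Gaussian variance at most $n/L$. Decoupling, symmetry and Gaussian domination give
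$$\big\langle e^{t\sum_iX_i/n}\big\rangle_L\le\Big(1+\frac{t^2u_{L/n}}{2n^2}+\frac{C_t}{n^4}\Big)^{n^2}.$$
Let $\ell\to\infty$ and then $n\to\infty$. We obtain $\limsup\langle e^{tX}\rangle_L\le e^{t^2u^*/2}$. The matching lower bound is (G2). So $X$ converges in law to $N(0,u^*)$ along our sequence.

**Step 2: $u^*=0$.** The form $nX$ is a signed sum of $2n$ side averages, one for each small square along the left and right sides. Decoupling and Lemma 3.3 give $\langle\cos n\beta X\rangle_L\ge c^{2n}$ once $L/n\ge\xi$. Hence
$$e^{-\beta^2n^2u^*/2}\ge c^{2n}\qquad\text{for every dyadic }n\ge2.$$
This forces $u^*=0$.

The difference of any two column averages is $n^{-1}\sum_{i\in I}X_i$, for some set $I$, plus a form of Gaussian variance at most $2/n+n/L$. The first term has variance at most $u_{L/n}$. So these differences tend to zero in $L^2$, uniformly in the two columns. The same holds for rows. This proves the first assertion.

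**Step 3: the mean locks.** Let $w_*=\liminf_{\ell\to\infty}\langle\cos\beta\bar\phi\rangle_L$. It is positive by Lemma 3.3. Choose a sequence with $\langle\cos\beta\bar\phi\rangle_{2L}\to w_*$ along which the law of $\beta y$ modulo $2\pi$ under $\langle\cdot\rangle_L$ converges. The Fourier coefficients $g_k$ of the limit satisfy $g_1\ge w_*$. By (G2), they also satisfy $g_2\ge g_1^4$.

In the square of side $2L$, let $y_1,y_2$ be the facing side averages of two adjacent quarters. Gaussian domination gives $\langle(y_1-y_2)^2\rangle_{2L}\le1/L$. Together with the first assertion in each quarter, this shows that $y_1-\bar\phi\to0$ in $L^2$.

Now decouple the quarters, but retain a term $J(y_1-y_2)^2$ in $Q$. This is allowed for $J\le L$, by Cauchy–Schwarz on the connecting edges. Summing over the relative shift in $a\mathbb Z$ produces the weight
$$1+2\sum_{k\ge1}\delta^{k^2}\cos k\beta(y_1-y_2),\qquad\delta=e^{-\beta^2/2J}.$$
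Applying (G1) to $\cos\beta y_1$ and passing to the limit, we get for all small $\delta$
$$w_*\ge g_1+\delta g_1(1+g_2-2g_1^2)-C\delta^2\ge g_1+\delta g_1(1-g_1^2)^2-C\delta^2.$$
Since $g_1\ge w_*>0$, it follows that $g_1=w_*=1$. ∎

## 5. Localisation

Tile the lattice by blocks $B$ of dyadic side $R$, to be chosen below with $\xi\le R\le C\xi$. Define
$$\|f\|_*^2=\sum_B\big(f(B)^2+\sigma_B(f)^2\big),\qquad\sigma_B(f)=\sup_{\mathcal E_B(k)\le1}\big(k(f1_B)-f(B)\bar k_B\big).$$
By (2.1),
$$\|f\|_*\le C\xi\|f\|_2,\qquad\|f\|_*^2\le C\xi\sum_jf_j^2,\tag{5.1}$$
where the $f_j$ are either the row sums or the column sums of $|f|$.

**Proposition 5.1.** *There are such an $R$ and $c_0>0$ for which the following holds in every free or periodic rectangle $\Lambda$ tiled by blocks, with shorter side $\ell\xi$.*

*(a) $\langle e^{\phi(f)}\rangle_\Lambda\le2$ if $f(\Lambda)=0$ and $\|f\|_*\le c_0$.*

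*(b) Every Ginibre measure on $\mathbb R^\Lambda$ with activity $z$ and $Q\ge\mathcal E_\Lambda+\ell\bar\phi^2$ satisfies $\langle e^{c\ell|\bar\phi|}\rangle\le C$.*

*(c) $Z':=\langle\sum_{n\in\mathbb Z}e^{-\ell(\bar\phi+an)^2/2}\rangle_\Lambda\ge1-C/\ell$.*

*Proof.* **Comparison model.** Delete any periodic edges. Replace the edges between adjacent blocks by $J$ times the squared difference of the facing side averages, where $J\le R$. This decreases $Q$.

Write $\phi|_B=an_B+\tilde\phi_B$, where $n_B\in\mathbb Z$ and $\tilde\phi_B$ has mean in $[-a/2,a/2)$. The comparison model is counting measure on $n$, times independent free-square laws for the $\tilde\phi_B$, times
$$\prod_ee^{-J(a\nabla_en+\eta_e)^2/2}.$$
Here $e$ runs over the edges of the block graph, and $\eta_e$ is a difference of side averages of $\tilde\phi$.

Write $e^{-J(ak+\eta_e)^2/2}=1_{k=0}+v_e(k)$. By Proposition 4.1, $\eta_e\to0$ in probability as $R/\xi\to\infty$. By Gaussian domination, it has uniformly Gaussian tails. Given $\epsilon>0$, we can therefore choose $J$ large, and then $R/\xi$ large, so that
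$$\sum_{k\in\mathbb Z}e^{|k|}\|v_e(k)\|_{L^8}\le\epsilon.\tag{5.2}$$

**Contours.** Call two edges adjacent if they share a vertex or a face. Split the support of $\nabla n$ into connected components $\chi$. The restriction of $\nabla n$ to $\chi$ is curl-free. It therefore equals $\nabla n^\chi$ for an integer function $n^\chi$ with median zero, which we choose compatibly with $n\mapsto-n$.

The function $n^\chi$ is supported within distance $C|\chi|$ of $\chi$. The isoperimetric inequality in a rectangle gives $\|n^\chi\|_2\le C\|\nabla n^\chi\|_1$. We have $n=n_*+\sum_\chi n^\chi$ with a free integer $n_*$. Thus
$$\phi(f)=an_*f(\Lambda)+\Theta(f),$$
where $\Theta(f)$ is a symmetric random variable that does not involve $n_*$. We claim that
$$\log Ee^{\Theta(f)}\le C\|f\|_*^2\qquad\text{if }\|f\|_*\le c.\tag{5.3}$$

Insert $e^{t\Theta(f)}$ and expand the product in the $v_e$. Factor out $\prod_Bm_B(t)$, where $m_B(t)=Ee^{t\tilde\phi_B(f)}$. By symmetry and Gaussian domination, $\sum_B\log m_B(1)\le C\|f\|_*^2$.

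What remains is a hard-core gas $\Xi(t)$ of polymers $\gamma$. A polymer is a connected edge set with curl-free integer labels $k_e$, where zero labels are allowed. Its activity is
$$\exp\Big(ta\sum_{\chi\subset\gamma}\sum_Bn^\chi_Bf(B)\Big)\;E\Big[\prod_{e\in\gamma}v_e(k_e)\prod_{B\in\gamma}\frac{e^{t\tilde\phi_B(f)}}{m_B(t)}\Big].$$

Let $\|f\|_{*,\gamma}$ be the norm restricted to blocks within distance $C|\gamma|$ of $\gamma$. For complex $t$ with $|t|\le c/\|f\|_{*,\gamma}$, the activity is analytic and bounded by $\prod_{e\in\gamma}4e^{|k_e|}\|v_e(k_e)\|_{L^8}$. To see this, use the bound on $\|n^\chi\|_2$, then Cauchy–Schwarz, then Hölder's inequality over four matchings of the grid. Within a matching the $\eta_e$ are independent.

For small $\epsilon$, the theorem of [KP] expresses $\log\Xi(t)$ as a sum over clusters $\mathcal C$ of polymers. The majorants $\bar\Phi(\mathcal C)$ built from the bounds above satisfy $\sum_{\mathcal C\ni B}\bar\Phi(\mathcal C)e^{|\mathcal C|}\le1$. Cauchy's estimate for each cluster gives
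$$|\log\Xi(1)+\log\Xi(-1)-2\log\Xi(0)|\le C\sum_{\mathcal C}\bar\Phi(\mathcal C)\|f\|_{*,\mathcal C}^2\le C\|f\|_*^2.$$
By symmetry this proves (5.3). Part (a) follows by (G1).

**The mean.** Take $f=1/|\Lambda|$, so that $\|f\|_*\le C/\ell$. Then $\bar\phi=an_*+\Theta$ with $Ee^{c\ell|\Theta|}\le C$. For $|t|\le c\ell$ with $c$ small,
$$e^{-\ell\Theta^2/2}\le\sum_ne^{-\ell(an+\Theta)^2/2},\qquad\sum_ne^{t(an+\Theta)-\ell(an+\Theta)^2/2}\le e^{|t\Theta|}+C.$$
These bounds and (G1) prove (b). They also prove (c), because the periodised Gaussian has positive Fourier coefficients. ∎

**Proof of existence and of Theorem 1(a).** Given $\mu^0_\Lambda$ and $f$, enclose $\Lambda$ in a much larger free square. Neutralise $f$ by a thinly spread charge outside $\Lambda$, where the field vanishes. Proposition 5.1(a) and (G1) give $\mu_\Lambda^0(e^{\phi(f)})\le2$ for $\|f\|_*\le c_0/2$.

The characteristic functions of $\mu^0_\Lambda$ are monotone in $\Lambda$. So these measures converge to a Gibbs measure $\mu_z$. It has all the lattice symmetries and is reflection positive. Moreover
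$$\mu_z(e^{\phi(f)})\le2\quad(\|f\|_*\le c_0/2),\qquad\mu_z(\phi(f)^2)\le C\|f\|_*^2.\tag{5.4}$$
With (5.1), this is the first bound in (a).

For the second bound, switch off the activity in $[-R,R]^2$. This lowers $\langle\cos\alpha\phi_0\rangle$. Now $\phi_0$ is the sum of $\phi(\rho)$ and an independent Gaussian of variance $\frac1{2\pi}\log R+O(1)$, where $\rho\le C/R$ is the exit distribution of the square.

Let $B$ be a block just above this square. The variance of $\phi(\rho)-\bar\phi_B$ is bounded, by (2.1). The variance of $\bar\phi_B$ is bounded by the argument for (5.4), using a large free square that lies above $[-R,R]^2$. Now (G2) gives the claim. ∎

## 6. There are no long sign clusters

Let $\Lambda$ be a $2L\times L$ rectangle, free or periodic. Let $\partial\Lambda$ be its outermost vertices, and let $\Lambda^t$ be the set of vertices at distance at least $tL$ from $\partial\Lambda$.

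Let $\mathsf m$ be the infinite measure (1.1) on $\mathbb R^\Lambda$, normalised by $\mathsf m(0\le\bar\phi<a)=1$. Put
$$\mathbf P=e^{-\ell\bar\phi^2/2}\,\mathsf m/Z'.$$
This is a Ginibre measure. By Proposition 5.1(c), its image modulo $a$ is $o(1)$ from $\langle\cdot\rangle_\Lambda$ in total variation.

We use the Edwards–Sokal representation of the signs:
$$e^{-(\phi_x-\phi_y)^2/2}=e^{-(|\phi_x|+|\phi_y|)^2/2}\big[1+1_{\phi_x\phi_y>0}(e^{2|\phi_x\phi_y|}-1)\big].$$
An edge is *open* when the second term is chosen. Under $\mathsf m$, given $|\phi|$ and the open edges, the clusters $A$ have independent fair signs. Put
$$M_A(f)=\sum_{x\in A}|\phi_x|f_x,\qquad m_A=M_A(1)/|\Lambda|,\qquad\Sigma=\sum_Am_A^2.$$

**Proposition 6.1.** $\mathbf P(\partial\Lambda\leftrightarrow\Lambda^{1/4})\to0$ *as* $\ell\to\infty$.

We show that, on average, a long cluster carries an amount of field at least proportional to its length. We then show that localisation makes this impossible. A variance bound alone just fails to give the contradiction, which is why Jones's theorem is needed.

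### 6.1. Explorations

An *exploration* reveals whole clusters one after another, with their field values, and stops according to what it has seen. Let $K$ be the explored set, $\psi=\phi1_{K^c}$, and $m=\bar\phi-\bar\psi$.

A closed edge from $x\in K$ to $y\notin K$ contributes $e^{-\psi_y^2/2}e^{-|\phi_x||\psi_y|}$. The second factor is a mixture of centred Gaussian factors in $\psi_y$. We include the mixing variables in the revealed data $\mathcal F$.

Given $\mathcal F$, the law of $\psi$ under $\mathsf m$ is then a Ginibre measure $\mu_K$ with $Q\ge\mathcal E_\Lambda$ and $\psi|_K=0$. Let $\mu_K'\propto e^{-\ell\bar\psi^2/2}\mu_K$. The conditional law under $\mathbf P$ is proportional to $e^{-\ell m\bar\psi}\mu'_K$.

**Lemma 6.2.** *$\mathbf E(\ell^2\Sigma)^2\le C$. For the exploration of the clusters of $\partial\Lambda$, $\mathbf Em^2\le C/\ell^2$.*

*Proof.* Suppose $K$ meets at least $L/2$ rows or at least $L/2$ columns. Let $\rho$ be uniform on points of $K$, one in each of them. Then $\bar\psi=\psi(|\Lambda|^{-1}-\rho)$, and this test function has squared norm at most $C/\ell$ by (5.1). Proposition 5.1(a) gives
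$$\mu_K(|\bar\psi|\ge u)\le Ce^{-c\sqrt\ell\,u}.$$
On $\{|\bar\psi|\le c\}$ we have $d\mu_K/d\mu_K'\le e^{c\ell|\bar\psi|/2}$, and Proposition 5.1(b) applies to $\mu'_K$. Together these bounds show that all moments of $\ell\bar\psi$ under $\mu_K$ are bounded.

Let $\Sigma_K$ be the part of $\Sigma$ from clusters outside $K$. Their signs are independent, so $\mu_K(\Sigma_K^p)\le\mu_K(\bar\psi^{2p})$ for integers $p\geq1$.

Put $w(t)=(1+|t|)^{-2}$. Then $\mathbf P\le Cw(\bar\phi)\mathsf m$ and $\mathsf m(w(\bar\phi))\le C$. From $w(s+t)\le w(s)(1+|t|)^2$ and Jensen's inequality we get, for constant $s$ and random variables $X$ and $H\ge0$,
$$E[w(s+X)H]\le E[w(s+X)]\;E(1+|X|)^2\;E[(1+|X|)^2H].\tag{6.1}$$
Applying this conditionally on $\mathcal F$ gives
$$\mathsf m\big(w(\bar\phi)[(\ell\bar\psi)^2+(\ell^2\Sigma_K)^4]\big)\le C.\tag{6.2}$$
Since $\mathbf E(\ell\bar\phi)^4\le C$ by Proposition 5.1(b), the bound on $m$ follows.

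Let $S_0$ be the bottom row and $S_1$ the middle row. Let $K_1$ consist of all clusters of $S_1$. Let $K_0$ be obtained by revealing the clusters of $S_0$ in order, stopping if one of them, $A^*$, meets $S_1$. Both explorations satisfy (6.2). Every cluster other than $A^*$ lies outside $K_0$ or outside $K_1$. So $\Sigma':=\Sigma-m_{A^*}^2\le\Sigma_{K_0}+\Sigma_{K_1}$, where $m_{A^*}=0$ if there is no such cluster.

Write $\bar\phi=\pm m_{A^*}+X$, where $X$ is a sum of independent signs with variance $\Sigma'$. Apply (6.1) to those signs, and then (6.2). This gives
$$\mathbf E(\ell X)^4\le C\,\mathsf m\big(w(\bar\phi)(\ell^2\Sigma')^2(1+\Sigma')^2\big)\le C.$$
Hence $\mathbf E(\ell m_{A^*})^4\le C$ as well. ∎

Now expand the tilt $e^{-\ell m\bar\psi}$. Evenness of $\mu'_K$ and Proposition 5.1(b) give, for any $g$ and $|m|\le c$,
$$\mathbf E[\cos\phi(g)|\mathcal F]=\cos\theta\;\mu_K'(\cos\psi(g))+O(m^2+|m\sin\theta|),\qquad\theta=\phi(g1_K).$$
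Consequently, for all $m$,
$$\mathbf E[\cos\phi(g)|\mathcal F]\ge\mu'_K(\cos\psi(g))-C(|\theta|\wedge1)-C(m^2\wedge1).\tag{6.3}$$

Tile $\Lambda$ by *cells* $b$ of side $r_0$. Call a cell *interior* if it is at distance at least $10r_0$ from $\partial\Lambda$, and let $\hat b$ be its $4r_0$-neighbourhood. Write $K\sim b$ if $K$ contains a path from $b$ to distance $6r_0$.

For an interior cell, let $\Delta_b$ be the sum of $\cos\phi(g)-\mathbf E\cos\phi(g)$ over the translate of $\mathcal G$ to $b$. By (G1), $\mu'_K(\cos\psi(g))\ge\mathbf E\cos\phi(g)$ for every $g$. So Lemma 3.4 and (6.3) give, for large $\ell$,
$$c\,1_{K\sim b}\le\mathbf E[\Delta_b|\mathcal F]+C\xi^{-2}\sum_{x\in K\cap\hat b}|\phi_x|+C(m^2\wedge1).\tag{6.4}$$

Apply this to the cluster $A_x$ of a single vertex $x$ and multiply by $|\phi_x|$. Since $\mathbf E[|\phi_x|\Delta_b]\le0$ by (G1),
$$\mathbf E\big[|\phi_x|1_{A_x\sim b}\big]\le C\,\mathbf E\big[|\phi_x|\big(\xi^{-2}M_{A_x}(1_{\hat b})+m_{A_x}^2\wedge1\big)\big].\tag{6.5}$$

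Let $\mathcal A$ be the set of clusters that join a point of $\Lambda^{1/10}$ to distance $L/200$. Let $N_A$ be the number of interior cells met by $A$. For $A\in\mathcal A$ we have $N_A\ge c\ell$. Sum (6.5) over all $x$ and $b$, and use Lemma 6.2:
$$\mathbf E\sum_{A\in\mathcal A}m_AN_A\le C\ell^2\,\mathbf E\Sigma\le C.\tag{6.6}$$

### 6.2. Long clusters carry little field

We use Jones's theorem [J] in the following form. Let $\mathcal T\subset\mathbb R^2$ be compact and connected. For a dyadic square $B$, let $\omega(B)$ be the width of the thinnest strip containing $\mathcal T\cap3B$. Then
$$\sum_B\frac{\omega(B)^2}{\operatorname{side}(B)}\le C\operatorname{length}(\mathcal T).\tag{6.7}$$
The principle that a random curve which is rarely straight must be long goes back to [AB].

**Lemma 6.3.** $\ell^2\,\mathbf E\sum_{A\in\mathcal A}m_A^2\to0$.

*Proof.* It suffices to show that, for each $\eta>0$,
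$$\mathbf P\big(\ell^2m_A\le\eta N_A\text{ for all }A\in\mathcal A\big)\to1.\tag{6.8}$$
Indeed, on this event we use (6.6), and on its complement we use Cauchy–Schwarz and Lemma 6.2.

Rescale $\Lambda$ to size $2\times1$, and put $\hat\phi=\phi/(\xi L)$ and $\hat M_A=M_A/(\xi L)$. Let $\|f\|=\|f\|_2/L$ be the rescaled $L^2$ norm. By Proposition 5.1 and decoupling, there is $c_1>0$ with the following properties.

* If $\|f\|\le c_1$, then $\mathbf Ee^{\hat\phi(f)}\le C$.
* If $f$ is a sum of $n$ mean-zero functions of norm at most $c_1$, supported on disjoint dyadic squares of lattice side at least $R$, then $\mathbf Ee^{\hat\phi(f)}\le2^n$.

The event $\Omega=\{\ell\Sigma\le1\}$ has probability tending to 1. Condition on $|\phi|$ and the open edges. The density of the signs relative to independent fair signs is then at least $e^{-\ell\bar\phi^2/2}$. Fix the sign of $A$ to be positive and apply Jensen's inequality to the other signs. The conditional expectation of $e^{\hat\phi(f)}$ is thus at least $\frac12e^{\hat M_A(f)-\ell\Sigma/2}$. Hence
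$$\mathbf P\big(\Omega,\ \max_A\hat M_A(f)\ge t\big)\le4e^{-t}\,\mathbf Ee^{\hat\phi(f)}.\tag{6.9}$$

Fix a small $\delta>0$ and integers $j_0<j_1$, and take $\ell$ large. We consider dyadic squares $B$ of side $2^{-j}$ with $j_0\le j\le j_1$. Apply (6.9) with $f=c_12^j1_B$ and take a union bound. Outside a subset of $\Omega$ of probability $C2^{-j_0}$,
$$\hat M_A(1_B)\le Cj2^{-j}\qquad\text{for all }A,\ j,\ B.\tag{6.10}$$

**Flat squares.** For each $B$ choose $C\delta^{-2}$ strips $T$ of width $4\delta2^{-j}$, such that the intersection of $B$ with any strip of half that width lies in one of them. Put
$$f_{B,T}=c\,2^j\delta^{-1/2}\Big(1_{T\cap B}-\frac{|T\cap B|}{|B|}1_B\Big).$$
This function has mean zero, and its norm is at most $c_1$ if $c$ is small. Call $B$ *flat* for $A$ if $A\cap B$ lies in one of these strips. In that case $\hat M_A(f_{B,T})\ge c2^j\delta^{-1/2}\hat M_A(1_B)$.

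There are at most $C4^j(C\delta^{-2})^n$ ways to choose a connected family of $n$ squares at level $j$, with a strip or nothing in each. Apply (6.9) to each resulting sum of functions $f_{B,T}$, with $t=Cn\log(1/\delta)$.

A cluster $A\in\mathcal A$ meets a connected family of $n_j(A)\ge c2^j$ squares. So, outside a further subset of $\Omega$ whose probability tends to zero as $j_0\to\infty$,
$$\sum_{B\text{ flat at level }j}\hat M_A(1_B)\le C\sqrt\delta\log(1/\delta)\,n_j(A)2^{-j}\qquad\text{for all }A\in\mathcal A\text{ and }j.\tag{6.11}$$

**Non-flat squares.** Let $A\in\mathcal A$ and put $\lambda_A=N_A/\ell\ge c$. Let $\mathcal T$ consist of the boundaries of all cells met by $A$, the boundary of the rectangle, and one connecting segment if needed. This set is connected, has length at most $C\lambda_A$, and passes within $O(1/\ell)$ of every point of $A$. In particular $n_j(A)\le C2^j\lambda_A$.

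If $B$ is not flat, then $\omega(B)\ge\delta2^{-j}$. Let $a_j$ be $2^{-j}$ times the number of non-flat squares at level $j$. By (6.7), $\sum_ja_j\le C\lambda_A/\delta^2$. Hence some $j\in[j_0,j_1]$ satisfies $ja_j\le C\lambda_A/(\delta^2\log(j_1/j_0))$.

At that level, use (6.11) for the flat squares and (6.10) for the others:
$$2\ell m_A=\hat M_A(1)\le C\lambda_A\Big(\sqrt\delta\log\frac1\delta+\frac1{\delta^2\log(j_1/j_0)}\Big).$$
Choose $\delta$ small, then $j_0$ large, then $j_1$ large. This proves (6.8). ∎

### 6.3. Proof of Proposition 6.1

Let $W=\mathbf E\sum_{x\in\Lambda^{1/10}}|\phi_x|1_{x\leftrightarrow\partial\Lambda}$. Sum (6.5) over $x\in\Lambda^{1/10}$ and over interior cells at distance at least $L/100$ from $x$.

If $x\leftrightarrow\partial\Lambda$, then $A_x\sim b$ for at least $c\ell$ of these cells. Only clusters in $\mathcal A$ contribute to the first term on the right of (6.5). By Lemmas 6.2 and 6.3,
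$$\ell W\le C|\Lambda|\,\ell^2\,\mathbf E\Big[\sum_{A\in\mathcal A}m_A^2+\Sigma^{3/2}\Big]=o(|\Lambda|).$$
Thus $\xi^{-2}W=o(\ell)$.

Now let $K$ consist of the clusters of $\partial\Lambda$. Take expectations in (6.4) and sum over $b\subset\Lambda^{1/8}$:
$$\ell\,\mathbf P(\partial\Lambda\leftrightarrow\Lambda^{1/4})\le C\xi^{-2}W+C\ell^2\,\mathbf Em^2=o(\ell).\qquad∎$$

**Corollary 6.4.** *For free $\Lambda$, uniformly over mean-zero $f$ supported in $\Lambda^{1/4}$,*
$$0\le\mu_z(\cos\phi(f))-\langle\cos\phi(f)\rangle_\Lambda\le o(1)\qquad(\ell\to\infty).$$
*At fixed $z$, the gradients under the periodic measures converge in law to those under $\mu_z$.*

*Proof.* The first inequality is (G1). For the second, apply (6.3) to the clusters of $\partial\Lambda$. By (G1), $\mu'_K(\cos\psi(f))\ge\mu_z(\cos\phi(f))$. The expected error terms tend to zero by Proposition 6.1 and Lemma 6.2. Finally, the periodic characteristic function lies between the free one and that of $\mu^0_{\Lambda\setminus\partial\Lambda}$. ∎

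## 7. The mass gap

The doubling argument in Step 3 is the purity criterion from the proof of the Haldane gap [O2]; see also [Ta, Gr]. We give it in full in our setting.

Consider a row of length $p$. A configuration is a field $\eta\in\mathbb R^p/a\mathbb Z$ together with a winding $w\in\mathbb Z$, meaning that $\eta_{x+p}=\eta_x+aw$. Let $W_w(\eta)$ be its energy in (1.1). The transfer operator $\mathsf T$ preserves $w$ and has kernel
$$e^{-W_w(\eta)/2}\sum_{n\in\mathbb Z}e^{-|\eta-\eta'+an\mathbf 1|^2/2}\,e^{-W_w(\eta')/2}.$$
This kernel is continuous and positive semidefinite. Its diagonal is integrable and summable over $w$, so $\mathsf T$ is trace class. Let $\lambda_0\ge\lambda_1\ge\dots\ge0$ be its eigenvalues. Then
$$Z(p,q):=\operatorname{tr}\mathsf T^q=\sum_{\mathbf w\in\mathbb Z^2}Z_{\mathbf w}(p,q),$$
where $Z_{\mathbf w}$ is the torus partition function with windings $\mathbf w$. In particular $Z(p,q)=Z(q,p)$. Put
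$$\delta(p,q)=\log\frac{Z(p,q)}{\lambda_0^q}=\log\Big(1+\sum_{i\ge1}(\lambda_i/\lambda_0)^q\Big),\qquad\delta_L=\delta(2L,L).$$

**Step 1: windings are negligible.** Cut the $2L\times L$ torus open to a free rectangle $\Lambda$. Let $\mathbf X\in\mathbb R^2$ be the pair of differences of opposite side averages. For $J\le L$, the cut edges contribute at least $J|a\mathbf w-\mathbf X|^2$ to $Q$. By (G3),
$$\frac{Z_{\mathbf w}}{Z_{\mathbf 0}}\le\frac{\langle e^{-J|a\mathbf w-\mathbf X|^2/2}\rangle_\Lambda}{\langle e^{-J|\mathbf X|^2/2}\rangle_\Lambda}.$$
By Proposition 5.1(a) and (5.1), $\langle|\mathbf X|^2\rangle_\Lambda\le C/\ell$. Sum over $\mathbf w\ne\mathbf 0$, let $\ell\to\infty$, and then let $J\to\infty$. This gives $Z(2L,L)/Z_{\mathbf 0}(2L,L)\to1$.

**Step 2: $\delta_L\to0$ as $\ell\to\infty$.** Let $\tilde{\mathsf T}$ be the operator on $L^2(\mathbb R^{2L})$ with $w=0$ and no sum over $n$. Schur's test, with the positive periodic eigenfunction of the sector $w=0$, gives $\|\tilde{\mathsf T}\|\le\lambda_0$. Put $k_q=\tilde{\mathsf T}^q(0,0)$. This equals $(v,\tilde{\mathsf T}^{q-2}v)$ with $v=\tilde{\mathsf T}(\cdot,0)$, so $k_L\le\lambda_0^{L/2}k_{L/2}$.

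Let $S_0,S_1$ be opposite rows of the torus. Under $\mathsf m$, the density of $\phi|_{S_1}$ at zero is $k_L/Z_{\mathbf 0}$. Given $\phi|_{S_0}=0$, it is $k_{L/2}^2/k_L$.

Explore the clusters of $S_0$. If they avoid $S_1$, then by (G1) the conditional density of $\phi|_{S_1}$ at zero is at least $k_{L/2}^2/k_L$. Fatou's lemma therefore gives
$$\frac{k_L}{Z_{\mathbf 0}}\ge\mathsf m(S_0\nleftrightarrow S_1)\,\frac{k_{L/2}^2}{k_L}.$$
It follows that
$$\lambda_0^L\ge(k_L/k_{L/2})^2\ge Z'\,\mathbf P(S_0\nleftrightarrow S_1)\,Z_{\mathbf 0}.$$
The event $S_0\leftrightarrow S_1$ is covered by two translates of the event in Proposition 6.1. Together with Proposition 5.1(c) and Step 1, this shows that $\delta_L\to0$.

**Step 3: doubling.** The spectral formula shows that $\delta(p,q)$ decreases in $q$, and that
$$\delta(p,2q)\le(e^{\delta(p,q)}-1)^2.$$
Put $\pi(p,q)=2\log Z(p,q)-\log Z(p,2q)$. Then $\delta(p,q)\le\pi(p,q)\le2\delta(p,q)$. The symmetry of $Z$ gives
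$$\pi(2p,q)-2\pi(p,q)=\pi(2q,p)-2\pi(q,p)\le\pi(2q,p).$$
Taking $p=2L$ and $q=L$ yields $\delta(4L,L)\le6\delta_L$. Hence $\delta_{2L}\le(e^{6\delta_L}-1)^2\le50\delta_L^2$ whenever $\delta_L\le1/200$.

By Step 2, this condition holds at some dyadic $L_0\le C\xi$. So $50\delta_L\le e^{-L/L_0}$ for all dyadic $L\ge L_0$. For each such width $2L$ we obtain
$$\lambda_1/\lambda_0\le e^{-1/L_0}.\tag{7.1}$$

**Step 4: infinite volume.** The top eigenvalue is simple. It lies in the sector $w=0$, since the sectors $\pm w$ have equal spectra. On the infinite cylinder, the rows modulo $a$ form a reversible Markov chain. By (7.1), inequality (1.2) holds there with $m=1/L_0$, for observables of the gradients.

The cylinder and the torus have the same local limit. To see this, let $H$ be a gradient observable of dyadic height $h$ with $|H|\le1$. Its insertion operator $\hat H$ has kernel bounded by that of $\mathsf T^h$. Since $L/h$ is an even integer, the Schatten norms satisfy $\|\hat H\|_{L/h}\le\|\mathsf T^h\|_{L/h}$. If $\Pi$ is the top spectral projection, Hölder's inequality gives
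$$|\operatorname{tr}\hat H\mathsf T^{L-h}(1-\Pi)|\le(\operatorname{tr}\mathsf T^L)^{h/L}\Big(\sum_{i\ge1}\lambda_i^L\Big)^{1-h/L}=o(\lambda_0^L).$$
By Step 1 and Corollary 6.4, the common limit is the gradient law of $\mu_z$.

So (1.2) holds under $\mu_z$ for bounded continuous local functions of the gradients. By (5.4), $\phi_x$ is the $L^2$ limit of $\phi_x-\bar\phi_B$ along growing squares $B$ in any half-plane containing $x$. Thus the gradients in a half-plane determine the field there, and (1.2) holds for all $L^2$ observables. This proves $\mathfrak m(z)\ge c/\xi$.

**Step 5: the upper bound.** For small $z$, take $g=\mathcal Lh$ from the proof of Lemma 3.4. That lemma and Corollary 6.4 give
$$\mu_z(\cos\phi(g))\le1-c,\tag{7.2}$$
so $\operatorname{Var}\phi(g)\ge c$. Split $g$ into its $O(\xi)$ rows. By (5.4) and the column version of (5.1), each row has variance at most $C\xi^{-2}$. Then (1.2) gives $c\le C\xi^{-1}(1+1/\mathfrak m(z))$. For large $\xi$ this implies $\mathfrak m(z)\le C/\xi$. Theorem 1 is proved. ∎

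## 8. The continuum limit

Write $\phi^\varepsilon(f)=\phi(f_\varepsilon)$, where $f_\varepsilon(x)$ is the integral of $f$ over $\varepsilon(x+[0,1)^2)$. Then $\|f_\varepsilon\|_2\le\varepsilon\|f\|_{L^2}$, and $\xi=\lambda^{-1/\kappa}/\varepsilon$ for small $\varepsilon$. Theorem 1(a) gives
$$Ee^{\phi^\varepsilon(f)}\le2\qquad\text{if }\|f\|_{L^2}\le c\lambda^{1/\kappa}.\tag{8.1}$$
So the fields are tight, and their characteristic functions $F^\varepsilon$ are equicontinuous on $L^2$. It suffices to prove convergence of $F^\varepsilon(f)$ for mean-zero $f\in C_c^\infty$, since these are dense in $L^2(\mathbb R^2)$.

**Removing the volume cutoff.** Let $D$ be a disc centred at the origin. Let $F_D^\varepsilon$ be the characteristic function of the model of §3 on $\mathbb Z^2$, with activity only in $D/\varepsilon$. This model is the limit, modulo $a$, of Dirichlet models in growing boxes.

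By (G1), $F_D^\varepsilon(f)$ lies between $F^\varepsilon(f)$ and the value in a free rectangle inside $D/\varepsilon$ that contains the support of $f_\varepsilon$. Corollary 6.4 shows that $F_D^\varepsilon(f)-F^\varepsilon(f)\to0$ as $D\uparrow\mathbb R^2$, uniformly in small $\varepsilon$.

**Removing the ultraviolet cutoff.** Fix $D$. Let $t=\tau/\varepsilon$ and $s=\sigma/\varepsilon$, with $\tau\le\sigma$ and $\lambda\sigma^\kappa\le1$. Put
$$F_D^{\varepsilon,\tau}(f)=\frac{E[\cos\psi_t(f_\varepsilon)\,e^{zV_t(\psi_t)}]}{E[e^{zV_t(\psi_t)}]}.$$
In either model, replacing the observed field by $\psi_s$ costs at most $C\sigma\|f\|_{L^2}$, by Gaussian domination. Hence (3.4) gives
$$|F_D^\varepsilon(f)-F_D^{\varepsilon,\tau}(f)|\le C\sigma\|f\|_{L^2}+C_{D,\lambda}\big(\sigma^{N\kappa-2}+\sigma^{-2}(\tau/\sigma)^{\kappa/2}\big)^{1/2}.$$
This is uniformly small if we choose first $\sigma$ and then $\tau$ small.

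At fixed $\tau$, the interaction $zV_t$ is uniformly bounded. Since $\Gamma_r(x,y)=\bar\Gamma((x-y)/r)+O(r^{-2})$, it equals
$$(c_*+o(1))\,\lambda\tau^{\kappa-2}\,\varepsilon^2\sum_{x\in D/\varepsilon}\cos\beta\psi_t(x)$$
for a constant $c_*>0$. The variances of differences of the rescaled field $\psi_t$ converge locally uniformly to $2\int_\tau^\infty(\bar\Gamma(0)-\bar\Gamma((x-y)/u))\,du/u$.

Expanding the exponential, every term is a convergent Riemann sum. So $F_D^{\varepsilon,\tau}(f)$ converges as $\varepsilon\downarrow0$, and the limit is rotation invariant because $\bar\Gamma$ is radial. The two uniform approximations show that $F^\varepsilon(f)$ converges to a rotation-invariant limit.

**Axioms and gap.** Translation invariance follows from lattice invariance and (8.1). Reflection invariance, reflection positivity, and (1.2) with $m=c\lambda^{1/\kappa}$ all pass to the limit. By (8.1), the Schwinger functions satisfy
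$$|S_n(f_1,\dots,f_n)|\le C_\lambda^n\,n!\prod_i\|f_i\|_{L^2},$$
which implies the growth condition of [OS]. So the axioms hold, the vacuum is unique, and the mass is positive. Since $z=(\lambda^{1/\kappa}\varepsilon)^\kappa$, changing $\lambda$ only dilates the field. The mass is therefore $M_\beta\lambda^{1/\kappa}$.

**The mass is finite.** The rescaled test functions in (7.2) converge in $L^2$ along a subsequence, so the limiting field is not zero. Cut any $f\in C_c^\infty$ into $n$ horizontal strips. By (5.1) and (5.4), each strip has variance $O(n^{-2})$. If the mass were infinite, the strips would be uncorrelated, and the field would vanish. Hence $M_\beta<\infty$.

**The limit is not Gaussian.** Cut a square $B$ into $n^2$ equal squares. Then $n^2\bar\phi_B$ is the sum of their means. Decoupling and Lemma 3.3 give, in the limit,
$$E\cos(n^2\beta\bar\phi_B)\ge\exp(-C_{B,\lambda}\,n^2\log n)\qquad(n\ge2).$$
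For a Gaussian field the left side would be $\exp(-n^4\beta^2\operatorname{Var}\bar\phi_B/2)$. This would force $\bar\phi_B=0$ for every square $B$, so the field would vanish, which we have excluded. Theorem 2 is proved. ∎
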